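\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mc}{\mathcal}
\newcommand{\inv}{^{-1}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\bar}{\overline}
\renewcommand{\hat}{\widehat}

\title[Refining relative cubulations]{Refining Relative Cubulations and the Sharpness of $C'(\frac16)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Einstein and Ng proved that relative cubulations of the factors of a $C'(\frac16)$--free product combine to a relative cubulation of the quotient. We extend this from small cancellation free products to every group that acts relatively geometrically on a CAT(0) cube complex with residually finite edge stabilizers: cubulations and relative cubulations of the peripheral subgroups always yield ones of the whole group. We also prove that the constant $\frac16$ is optimal. For every $\lambda>\frac16$, a free product of at least three nontrivial finitely generated groups has an infinite $C'(\lambda)$ quotient that is hyperbolic relative to the factors and has property (T). The same holds for $C(p)$, for every $p$. In particular, no condition $C(p)$ implies cubulation.
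\end{abstract}

\maketitle

\section{Introduction}

Hyperbolic groups need not be residually finite \cite{Ope26}, but by Agol's theorem \cite{Ago13} they are if they are \textbf{cubulated}, that is, if they act properly and cocompactly on a CAT(0) cube complex. Likewise, a relatively hyperbolic group with residually finite peripherals is residually finite if it is \textbf{relatively cubulated}, that is, if it has a relatively geometric action in the sense of Einstein and Groves \cite{EG20,EG22}. Small cancellation theory is a basic source of both kinds of action, starting with Wise's cubulation of finitely presented $C'(\frac16)$ groups \cite{Wis04}. This article studies how far such results extend. One consequence of our work is the following.

\begin{theorem}\label{T:classical}
For every $\lambda>\frac16$, there is an infinite hyperbolic group with property (T) that has a finite $C'(\lambda)$ presentation. For every $p$, there is one that has a finite $C(p)$ presentation.
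\end{theorem}

These groups fix a point whenever they act on a finite-dimensional CAT(0) cube complex \cite{NR97}. Whether $C(p)$ groups are cubulated is a question going back to Wise \cite{Wis04}. Munro and Petyt \cite{MP} found a non-hyperbolic, virtually special $C(6)$ group with no cocompact cubulation, and recorded as open whether some $C(p)$ implies cubulation. Theorem~\ref{T:classical} shows that none does.

Martin and Steenbock \cite{MS17} proved that $C'(\frac16)$--free products of cubulated groups are cubulated; see also \cite{JW}. Einstein and Ng \cite[Theorem 1.2]{EN} proved that a $C'(\frac16)$--free product of relatively cubulated pairs $(A_i,\mc P_i)$ is cubulated relative to $\bigcup\mc P_i$. With Krishna, Montee and Steenbock, they extended both statements to random quotients of free products at density below $\frac16$ \cite{EKMNS}. These arguments prolong the hyperplanes of a factor across relator polygons, and they need the resulting walls to be tree-like. Our main theorem needs no free product and no polygonal complex.

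\begin{theorem}\label{T:main}
Let $G$ be finitely generated, and let $(G,\mc Q)$ act relatively geometrically on a CAT(0) cube complex with residually finite edge stabilizers.
\begin{enumerate}
\item Let each $Q\in\mc Q$ be hyperbolic relative to a collection $\mc P_Q$, and put $\mc P=\bigcup\mc P_Q$. Then $(G,\mc P)$ is relatively cubulated if and only if every $(Q,\mc P_Q)$ is.
\item $G$ is cubulated if and only if every $Q\in\mc Q$ is.
\end{enumerate}
\end{theorem}

The hypothesis holds for arbitrary peripheral subgroups when the edge stabilizers are finite. This is the case for the cubulations relative to the factors in \cite{EN,EKMNS}, whose wall stabilizers meet the conjugates of the factors in finite groups. Taking those actions as input, Theorem~\ref{T:main} recovers all the combination theorems above. It also removes the blowup and its three projection hypotheses from the general criterion of \cite[Section 8]{EN}.

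The hypothesis also holds for \emph{every} relatively geometric action when the peripherals are residually finite. For example, every group that is cubulated relative to free abelian subgroups is cubulated. For hyperbolic $G$, the forward construction in (2) was known from work of Groves and Manning \cite[Theorem D]{GM23}.

After Theorem~\ref{T:main}, small cancellation is needed only for the cubulation relative to the factors. One would like to weaken $C'(\frac16)$ there, say to $C'(\frac15)$ or to $C(7)$. This is impossible, even if relative hyperbolicity is assumed.

\begin{theorem}\label{T:sharp}
Let $A_1,\dots,A_n$ be nontrivial finitely generated groups with $n\ge3$. Fix either a condition $C'(\lambda)$ with $\lambda>\frac16$ or a condition $C(p)$. There is a finite set of relators in $A_1*\dots*A_n$ satisfying this condition, with quotient $G$, such that:
\begin{enumerate}
\item the $A_i$ embed as proper subgroups, and $G$ is hyperbolic relative to them;
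\item $G$ is infinite and has property (T).
\end{enumerate}
In particular, $G$ is not cubulated relative to any collection of proper subgroups.
\end{theorem}

Thus the theorems of Wise, Martin--Steenbock and Einstein--Ng hold for $C'(\lambda)$ exactly when $\lambda\le\frac16$. We do not know whether the hypothesis on edge stabilizers in Theorem~\ref{T:main} can be removed, or whether the groups in Theorem~\ref{T:classical} are residually finite.

\subsection{Structure of this paper:}
Section~\ref{S:background} states the results that we quote. In Section~\ref{S:quotients} we follow Agol \cite{Ago13} in passing to a quotient where hyperplanes become compact, and we use it to build convex subcomplexes that meet a peripheral subgroup in a prescribed way. In Section~\ref{S:walls} these subcomplexes support extensions of walls from $Q$ to $G$. Theorem~\ref{T:main} is proved in Section~\ref{S:main}.

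Section~\ref{S:T} is independent of the others and proves Theorems~\ref{T:classical} and~\ref{T:sharp}. Using an expander to force property (T) is an idea of Gromov \cite{Gro03}, which gives \emph{graphical} small cancellation examples \cite{OW07}. To reach the classical conditions we use the derandomized squaring of Rozenman and Vadhan \cite{RV05}, a form of the generator of \cite{INW94}. For the metric condition we then subdivide the relators, as Gol'berg \cite{Gol78} did for $\lambda>\frac15$.

\section{Background}\label{S:background}

\subsection{Relative hyperbolicity and Dehn filling}
We refer to \cite{Hru10} for relative hyperbolicity and relative quasiconvexity. Ambient groups are finitely generated, finite peripheral subgroups are discarded, and $K^g=gKg\inv$. Conjugates of peripheral subgroups are \textbf{maximal parabolics}. The peripheral family is \textbf{almost malnormal}: if $Q\cap (Q')^g$ is infinite, then $Q=Q'$ and $g\in Q$. A subgroup is \textbf{full} if it meets each maximal parabolic in a finite or finite index subgroup.

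\begin{proposition}[{\cite[Corollary 1.14]{DS05}, \cite[Theorems 1.1, 1.3]{Yan14}, \cite[Section 9]{Hru10}}]\label{P:refine}
Let $(G,\mc Q)$ and all $(Q,\mc P_Q)$ be relatively hyperbolic, and put $\mc P=\bigcup\mc P_Q$. Then $(G,\mc P)$ is relatively hyperbolic, and each $Q$ is full and relatively quasiconvex in it. Relative quasiconvexity in $(G,\mc P)$ implies relative quasiconvexity in $(G,\mc Q)$. The converse holds for a subgroup $K$ if every $K^g\cap Q$ is relatively quasiconvex in $(Q,\mc P_Q)$.
\end{proposition}

A relatively quasiconvex subgroup is \textbf{strongly quasiconvex} if its parabolic subgroups are finite. The \textbf{height} of $K$ is the largest number of distinct cosets $g_iK$ with $\bigcap K^{g_i}$ infinite. For the \textbf{relative height}, the intersection must also be non-parabolic.

\begin{proposition}[{\cite{HW09,Hru10,Osi06}}]\label{P:strong}
A strongly quasiconvex subgroup $K$ of $(G,\mc Q)$ is hyperbolic and has finite height. The sets of cosets $\{g_iK\}$ with $\bigcap K^{g_i}$ infinite form finitely many $G$--orbits, and these intersections are strongly quasiconvex. If $\mc C$ is a finite almost malnormal family of strongly quasiconvex subgroups, then $(G,\mc Q\cup\mc C)$ is relatively hyperbolic.
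\end{proposition}

A \textbf{filling} of $(G,\mc Q)$ is the quotient $\bar G$ by the normal closure of kernels $N_Q\lhd Q$. It is a \textbf{$K$--filling} if $N_Q^g\le K$ whenever $K\cap Q^g$ is infinite. These conjugates then define an induced filling of $K$. ``Sufficiently long'' means that the kernels avoid a certain finite subset of $G\smallsetminus\{1\}$.

\begin{theorem}[{\cite[Theorem 1.1]{Osi07}, \cite[Lemma 3.7, Propositions 4.5--4.7, Theorem 7.15]{GM21}}]\label{T:fill}
Let $K$ be relatively quasiconvex in $(G,\mc Q)$, and let $S\subseteq G\smallsetminus K$ be finite. For all sufficiently long $K$--fillings:
\begin{enumerate}
\item the groups $\bar Q=Q/N_Q$ embed in $\bar G$, which is hyperbolic relative to them;
\item the image $\bar K$ is the induced filling of $K$, is relatively quasiconvex, and misses $\bar S$;
\item the relative height of $\bar K$ is at most that of $K$;
\item if $K$ meets every conjugate of $Q$ finitely, then $\bar K$ meets every conjugate of $\bar Q$ finitely.
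\end{enumerate}
\end{theorem}

Item (4) comes from the proof of \cite[Proposition 4.5]{GM21}. In the cusped space, geodesics between points of $\bar K$ stay uniformly close to images of geodesics between points of $K$. They therefore enter the horoballs of $\bar Q$ only to bounded depth.

Throughout, ``virtually special'' means virtually compact special. Such groups are residually finite.

\begin{theorem}[Malnormal Special Quotient Theorem, {\cite{Wis21,AGM16}}]\label{T:msqt}
Let $K$ be hyperbolic and virtually special, and let $(K,\mc D)$ be relatively hyperbolic. There are finite index subgroups $\dot D\le D$, for $D\in\mc D$, such that every filling with finite index kernels $N_D\le\dot D$ is hyperbolic and virtually special.
\end{theorem}

\subsection{Relatively geometric actions}

\begin{definition}[\cite{EG20}]
An action of a relatively hyperbolic pair $(G,\mc Q)$ on a CAT(0) cube complex $X$ is \textbf{relatively geometric} if it is cocompact, each $Q\in\mc Q$ fixes a point, and each infinite cell stabilizer has finite index in a maximal parabolic.
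\end{definition}

We subdivide every given cube complex once. Then elliptic subgroups fix vertices and no hyperplane is inverted. Residual finiteness of edge stabilizers is preserved, since it is a commensurability invariant and passes to subgroups. Stabilizers are denoted by subscripts.

\begin{lemma}\label{L:basic}
Let $(G,\mc Q)$ act relatively geometrically on $X$, and let $Q$ be a maximal parabolic.
\begin{enumerate}
\item The cubes whose stabilizers have finite index in $Q$ form a finite convex subcomplex $F_Q$ with stabilizer $Q$. Distinct maximal parabolics give disjoint subcomplexes. Vertices at distance one from $F_Q$ have finite stabilizers.
\item If $K\le G$ acts cocompactly on a convex subcomplex $Y$, then $K$ is relatively quasiconvex. If $K\cap Q$ is infinite, it fixes a vertex of $Y\cap F_Q$. In particular, $K$ acts relatively geometrically on $Y$.
\item The stabilizer $G_U$ of a hyperplane $U$ is full and acts cocompactly on the carrier of $U$. The group $G_U\cap Q$ is infinite if and only if $U$ crosses $F_Q$.
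\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from \cite[Proposition 3.5]{EG22}, almost malnormality and the subdivision. Collapsing every $F_Q$ to a point is a quasi-isometry from $X^{(1)}$ to a fine hyperbolic graph for $(G,\mc Q)$ \cite{EGN}. The image of $Y^{(1)}$ is connected, quasiconvex and $K$--cocompact, so $K$ is relatively quasiconvex by \cite[Theorem 1.7]{MPW11}. The group $K\cap Q$ fixes the vertex of $Y$ nearest to a vertex fixed by $Q$, which gives (2).

Cocompactness in (3) is standard. If $G_U\cap Q$ is infinite, it fixes a vertex of the carrier and hence an edge dual to $U$. That edge lies in $F_Q$. Conversely, the stabilizer of an edge of $F_Q$ dual to $U$ lies in $G_U$ and has finite index in $Q$.
\end{proof}

\begin{theorem}[{\cite[Theorem 1.3, Corollary 4.2]{EG22}}]\label{T:EG}
Let $(G,\mc Q)$ act relatively geometrically on $X$. Every full relatively quasiconvex subgroup acts cocompactly on a convex subcomplex. There are finite index subgroups $\dot Q\le Q$ such that every sufficiently long filling with finite index kernels $N_Q\le\dot Q$ is hyperbolic and virtually special.
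\end{theorem}

For a set $\mc W$ of hyperplanes, a \textbf{$\mc W$--component} is a component of the subcomplex consisting of all vertices and all cubes whose hyperplanes lie in $\mc W$.

\begin{lemma}\label{L:component}
Let $M\le G$ preserve $\mc W$, and let $Y$ be a $\mc W$--component that meets finitely many $M$--orbits of edges. Then $Y$ is convex, and $M_Y$ acts cocompactly on it. Any element of $M$ taking a vertex of $Y$ into $Y$ lies in $M_Y$. If $M_Y\cap Q$ is infinite, then $Y$ meets $F_Q$ and $M_Y\cap Q$ has finite index in $M\cap Q$.
\end{lemma}

\begin{proof}
Only hyperplanes of $\mc W$ separate vertices of $Y$, so $Y$ is convex. Since $M$ permutes the $\mc W$--components, an element taking a vertex of $Y$ into $Y$ preserves $Y$. Hence $Y$ has finitely many $M_Y$--orbits of edges. An edge with finite stabilizer lies in finitely many cubes, and a cube of positive dimension with no such edge lies in one of the disjoint finite complexes $F_Q$. So the action is cocompact. Finally, if $M_Y\cap Q$ is infinite, Lemma~\ref{L:basic} gives a vertex $y\in Y\cap F_Q$, and $M_y\le M_Y$ has finite index in $M\cap Q$.
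\end{proof}

\subsection{Almost invariant sets and dual cube complexes}\label{SS:walls}
A subset of a $K$--set is \textbf{$K$--finite} if it meets finitely many orbits. Subgroups act on $G$ by left multiplication. A $K$--finite subset of $G$ meets any set $gQs$ in a $(K\cap Q^g)$--finite set.

A set $B\subseteq G$ is \textbf{$K$--almost invariant} if $KB=B$ and $B\mathbin\triangle Bg$ is $K$--finite for every $g\in G$. It defines a left-invariant pseudometric
\[
d_B(g,g')=\#\{uK\in G/K: uB\text{ contains exactly one of }g,g'\}.
\]
Changing $B$ by finitely many $K$--orbits changes $d_B$ by a bounded amount. A halfspace $\mathfrak h$ of a CAT(0) cube complex with a $G$--action and base vertex $o$ gives the $G_{\mathfrak h}$--almost invariant set $\{g:go\in\mathfrak h\}$. If we take one halfspace for each orbit of hyperplanes, then $\sum d_B(g,g')$ is the combinatorial distance from $go$ to $g'o$.

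Conversely, take finitely many pairs $(B,K)$, discarding those with $B=\emptyset$ or $B=G$. The translates of the partitions $\{B,G\smallsetminus B\}$ are \textbf{walls}. The group $K$ has finite index in the stabilizer of its wall, because the Cayley graph edges leaving $B$ form a nonempty $K$--finite set. So $\sum d_B$ is bi-Lipschitz to an orbit pseudometric on the dual CAT(0) cube complex $C$.

A wall \textbf{cuts} a subgroup $Q$ if both of its sides have infinite intersection with some finite neighborhood of $Q$. Orienting every other wall towards the side with this property determines a $Q$--invariant convex subcomplex $C(Q)$, whose hyperplanes are the walls that cut $Q$.

\begin{theorem}[{\cite[Theorem 7.12]{HW14}}]\label{T:HW}
If each $K$ is relatively quasiconvex in $(G,\mc Q)$, then $C$ is covered by the $G$--translates of a compact subcomplex and of the complexes $C(Q)$, $Q\in\mc Q$.
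\end{theorem}

\begin{definition}
A peripheral coset $gQ$ is \textbf{inert} for $(B,K)$ if either $K\cap Q^g$ has finite index in $Q^g$, or $K\cap Q^g$ is finite and $B\cap gQ$ is finite or cofinite in $gQ$.
\end{definition}

\begin{lemma}\label{L:inert}
If $K$ is relatively quasiconvex, only finitely many of the walls $g\inv B$ with $gQ$ inert cut $Q$. If $(B,K)$ comes from a halfspace of a relatively geometric action, every peripheral coset is inert.
\end{lemma}

\begin{proof}
Suppose $K\cap Q^g$ is finite. If $B\cap gQ$ is finite, then so is each $B\cap gQs$, by almost invariance. The same holds for the complement of $B$. So an inert coset gives a wall that cuts $Q$ only if $K\cap Q^g$ has finite index in $Q^g$. There are finitely many such double cosets $KgQ$ \cite[Theorem 9.1]{Hru10}, and each gives a finite $Q$--orbit of walls.

For the second statement, $K$ is full by Lemma~\ref{L:basic}. Let $Q$ fix the vertex $v$. The set of $u\in G$ for which the hyperplane separates $uo$ from $uv$ is $K$--finite, and $uv$ is constant on $gQ$. Hence $B\cap gQ$ or its complement in $gQ$ is $(K\cap Q^g)$--finite.
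\end{proof}

\section{Quotients in which hyperplanes are compact}\label{S:quotients}

\subsection{Weak separation relative to the peripherals}
We first adapt the weak separation theorem of Agol, Groves and Manning \cite[Appendix]{Ago13} so that chosen peripheral subgroups survive. The induction on height is theirs.

\begin{lemma}\label{L:weak}
Let $K$ be a virtually special, strongly quasiconvex subgroup of $(G,\mc Q)$, and let $S\subseteq G\smallsetminus K$ be finite. There is a quotient $\bar G$ in which $\bar K$ is finite and misses $\bar S$, and in which $\mc Q$ embeds as an almost malnormal family.
\end{lemma}

\begin{proof}
Let $h$ be the height of $K$. If $h=0$, take $\bar G=G$. Otherwise, consider the sets $\tau$ of $h$ cosets for which $I_\tau=\bigcap_{gK\in\tau}K^g$ is infinite. The stabilizer $C_\tau$ of $\tau$ contains $I_\tau$ with finite index, so it is strongly quasiconvex and residually finite. By maximality of $h$, the group $C_\tau\cap K^g$ is infinite only if $gK\in\tau$. Thus $C_\tau\cap C_{\tau'}$ is finite for $\tau\ne\tau'$.

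Let $\mc C$ contain one $C_\tau$ for each orbit of sets $\tau$. By Propositions~\ref{P:strong} and~\ref{P:refine}, $(G,\mc Q\cup\mc C)$ is relatively hyperbolic and $K$ is relatively quasiconvex in it. The relative height of $K$ is now less than $h$.

Fill the members of $\mc Q$ trivially, and fill each $C_\tau\in\mc C$ along a finite index normal subgroup contained in $I_\tau$. This is a $K$--filling. By residual finiteness, we can choose the kernels so that Theorems~\ref{T:fill} and~\ref{T:msqt} both apply. The quotient is hyperbolic relative to an embedded copy of $\mc Q$. The image of $K$ is virtually special and strongly quasiconvex, and it misses the image of $S$. Its height equals its relative height, which is less than $h$. We conclude by induction.
\end{proof}

\begin{proposition}\label{P:weak}
Let $(G,\mc Q_0\sqcup\mc Q_1)$ act relatively geometrically on $X$, where the members of $\mc Q_0$ are residually finite. Let $K_1,\dots,K_r$ be full subgroups that act cocompactly on convex subcomplexes and meet all conjugates of members of $\mc Q_1$ finitely. Let $S_i\subseteq G\smallsetminus K_i$ be finite. Then there is $N\lhd G$ such that:
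\begin{enumerate}
\item the $K_i$ and the members of $\mc Q_0$ have finite image in $G/N$;
\item $N\cap K_iS_i=\emptyset$ for each $i$;
\item $\mc Q_1$ embeds in $G/N$ as an almost malnormal family.
\end{enumerate}
\end{proposition}

\begin{proof}
Fill $\mc Q_1$ trivially and $\mc Q_0$ along finite index kernels. By fullness and residual finiteness, we can choose the kernels so that Theorem~\ref{T:fill} applies to each $(K_i,S_i)$ and Theorem~\ref{T:EG} applies to the induced filling of each $K_i$. Then $(\bar G,\mc Q_1)$ is relatively hyperbolic, and each $\bar K_i$ is virtually special, strongly quasiconvex and disjoint from $\bar S_i$.

The free product of $\bar G$ with the free group on $t_1,\dots,t_r$ is hyperbolic relative to $\mc Q_1$. Its subgroup $K=\bar K_1^{t_1}*\dots*\bar K_r^{t_r}$ is virtually special. By normal forms, $K$ is strongly quasiconvex and misses $S=\bigcup\bar S_i^{t_i}$. Apply Lemma~\ref{L:weak} to $(K,S)$, and let $N$ be the kernel of the map from $G$ to the resulting quotient.
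\end{proof}

\subsection{Convex subcomplexes with a prescribed peripheral intersection}
From here until the end of Section~\ref{S:walls}, $(G,\mc Q)$ acts on $X$ as in Theorem~\ref{T:main}. Fix $Q\in\mc Q$ and put $F=F_Q$. Let $\mc E$ be the set of hyperplanes dual to edges that \textbf{leave} $F$, meaning that they have exactly one endpoint in $F$. By convexity, no member of $\mc E$ crosses $F$. The group $Q$ acts on $\mc E$ with finite stabilizers and finitely many orbits.

\begin{proposition}\label{P:over}
Let $H\le Q$, and let $\mc U\subseteq\mc E$ be $H$--invariant and $H$--finite. There is a subgroup $L\le G$ acting cocompactly on a convex subcomplex $Y\supseteq F$ such that:
\begin{enumerate}
\item $L\cap Q=H$;
\item for $U\in\mc U$, the carrier of $U$ lies in $Y$, and $L\cap G_U$ has finite index in $G_U$;
\item no member of $\mc E$ crosses an $L$--translate of $F$;
\item if a maximal parabolic $Q'$ is not $L$--conjugate to $Q$, then $L\cap Q'$ is finite or has finite index in $Q'$.
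\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: separating $\mc E$ from the translates of $F$.}
Let $\mc Q_0$ consist of those $Q'\in\mc Q$ for which $F_{Q'}$ contains an edge, and let $\mc Q_1$ be the rest. The members of $\mc Q_0$ are residually finite by hypothesis. By Lemma~\ref{L:basic}, Proposition~\ref{P:weak} applies to any finite list of hyperplane stabilizers. So there is $N_1\lhd G$ that meets every hyperplane stabilizer in a subgroup of finite index.

If $U\in\mc E$ and $V$ crosses $F$, then $\{g:gV=U\}$ is empty or is a coset $G_Us$ with $s\notin G_U$. There are finitely many $Q$--orbits of such pairs $(U,V)$. By Proposition~\ref{P:weak}(2), we may assume that $N_1$ misses all of these cosets. Put $M=N_1Q$. Then no member of $\mc E$ crosses an $M$--translate of $F$.

Let $\mc W_1$ consist of the $M$--translates of the hyperplanes that cross $F$ or the carrier of a member of $\mc E$. Since $N_1\cap G_U$ acts cocompactly on the carrier of every hyperplane $U$, the set $\mc W_1$ is $M$--finite, and so is the set of edges dual to it. Let $Y_1$ be the $\mc W_1$--component containing $F$, and put $G_1=M_{Y_1}$. Lemma~\ref{L:component} applies. The complex $Y_1$ contains the carrier of every $U\in\mc E$, and $G_1$ contains $Q$ and each such $N_1\cap G_U$.

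Suppose $G_1\cap Q'$ is infinite, where $Q'$ is a maximal parabolic. If $Q'$ is conjugate to a member of $\mc Q_0$, then $M\cap Q'$ has finite index in $Q'$, and hence so does $G_1\cap Q'$. Otherwise $Q'$ embeds in $G/N_1$ and meets the image of $Q$ in an infinite group. Then $Q\in\mc Q_1$, and almost malnormality gives $Q'=Q^g$ with $g\in M$. Since $gF$ meets $Y_1$, we get $g\in G_1$. Thus $G_1$ is full and acts relatively geometrically on $Y_1$, and its peripheral subgroups other than $Q$ are residually finite.

\textbf{Step 2: replacing $Q$ by $H$.}
We now work in $Y_1$. Let $\mc V$ be the set of hyperplanes that cross a $G_1$--translate of $F$. As $\mc V\cap\mc E=\emptyset$, each translate of $F$ is a $\mc V$--component. Consider the stabilizers in $G_1$ of the other $\mc V$--components and of the hyperplanes not in $\mc V$. They form finitely many conjugacy classes. By Lemmas~\ref{L:basic} and~\ref{L:component}, they satisfy the hypotheses of Proposition~\ref{P:weak} for $G_1$, with $\mc Q_1=\{Q\}$. Let $N\lhd G_1$ be the resulting subgroup. Since $N\cap Q$ is trivial, $NH\cap Q=H$.

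Let $\mc W$ consist of $\mc V$ and the $NH$--translates of the hyperplanes that cross the carrier of a member of $\mc U$. As in Step 1, the edges of $Y_1$ dual to $\mc W\smallsetminus\mc V$ form an $NH$--finite set. Let $Y$ be the $\mc W$--component containing $F$. Each $\mc V$--component in $Y$ other than $F$ contains an endpoint of such an edge, so these $\mc V$--components form an $NH$--finite set. Each of them meets finitely many $N$--orbits of edges, because it is finite or its stabilizer has finite image in $G_1/N$. By Lemma~\ref{L:component}, $L=(NH)_Y$ acts cocompactly on the convex subcomplex $Y$.

The complex $Y$ contains $F$ and the carrier of each $U\in\mc U$. So $L$ contains $H$ and $N\cap G_U$, which gives (1) and (2). Item (3) holds because $L\le M$. For (4), suppose $L\cap Q'$ is infinite. If $Q'$ is not $G_1$--conjugate to $Q$, then $N\cap Q'$ has finite index in $Q'$, and so does $L\cap Q'$ by Lemma~\ref{L:component}. If it is, then almost malnormality in $G_1/N$ gives $Q'=Q^g$ with $g\in N$. Since $gF$ meets $Y$, we have $g\in L$.
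\end{proof}

\section{The Construction of the Walls}\label{S:walls}

\subsection{A projection to the peripheral subgroup}
Assume $G\ne Q$, so that $\mc E\ne\emptyset$. If two members of $\mc E$ cross, then by Helly's theorem they do so in a square that meets $F$. Hence there are finitely many $Q$--orbits of crossing pairs in $\mc E$, and each member of $\mc E$ crosses finitely many others.

For a vertex $x\notin F$, let $\sigma(x)$ be the nonempty set of members of $\mc E$ that separate $x$ from $F$. Any two members of $\sigma(x)$ cross. Indeed, their four quadrants contain $x$, $F$, and the outer endpoints of two edges leaving $F$.

Choose representatives $U_1,\dots,U_k$ for the $Q$--orbits in $\mc E$. Let $x_0$ be the outer endpoint of an edge that leaves $F$ and is dual to $U_1$. It has finite stabilizer, so its orbit misses every $F_{Q'}$. Choose a $Q$--equivariant map $\pi\colon G\to Q$ with $\pi(1)=1$ such that, for each $g$, we have $\pi(g)U_i\in\sigma(gx_0)$ for some $i$.

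\begin{proposition}\label{P:extend}
Let $H\le Q$, and let $B\subseteq Q$ be $H$--almost invariant in $Q$. There are a relatively quasiconvex subgroup $K$ of $(G,\mc Q)$, a $K$--almost invariant set $\hat B\subseteq G$, and an $H$--finite set $E\subseteq Q$ with the following property. Every peripheral coset is inert for $(\hat B,K)$, except possibly for at most two $K$--orbits of cosets of $Q$, which we call \textbf{active}. Each active coset has a representative $l$ such that:
\begin{enumerate}
\item $K\cap Q^l=H^l$;
\item $l\inv\hat B$ or its complement agrees with $\pi\inv(B)$ outside $\pi\inv(E)$.
\end{enumerate}
The coset $Q$ is active, with $l=1$.
\end{proposition}

The rest of this section proves Proposition~\ref{P:extend}.

\subsection{Splitting the translates of $F$}
Put $\mc E_B=\{qU_i:q\in B,\ 1\le i\le k\}$. Since $B$ is almost invariant and stabilizers in $Q$ of members of $\mc E$ are finite,
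\begin{equation}\label{E:almost}
\{q\in Q:qU\in\mc E_B\}\mathbin\triangle B\ \text{ is $H$--finite for every }U\in\mc E.
\end{equation}
Let $\mc U$ be the set of members of $\mc E_B$ that cross a member of $\mc E\smallsetminus\mc E_B$. It is $H$--invariant. It is $H$--finite by \eqref{E:almost}, because there are finitely many orbits of crossing pairs. Let $L$ and $Y$ be given by Proposition~\ref{P:over}.

Form a graph $X^s$ from $X^{(1)}$ as follows. Replace each translate $lF$, $l\in L$, by two vertices $lf^+$ and $lf^-$ joined by a \textbf{new edge}. Attach an edge leaving $lF$ to $lf^+$ if it is dual to a member of $l\mc E_B$, and to $lf^-$ otherwise. This is well defined because $L_F=H$, and $L$ acts on $X^s$. A path in $X^{(1)}$ determines a path in $X^s$: each passage through some $lF$ becomes a vertex or a new edge.

The \textbf{cut edges} are the new edges and the edges dual to members of $L\mc U$. They form an $L$--finite set, by Proposition~\ref{P:over}(2). A \textbf{region} is a component of $X^s$ with the open cut edges removed.

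\begin{lemma}\label{L:cut}
There is a set $R$ of vertices of $X^s$, containing $f^+$ but not $f^-$, such that every edge leaving $R$, other than the new edge at $F$, is dual to a member of $\mc U$. In particular, $lf^+$ and $lf^-$ lie in different regions for every $l\in L$.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:over}(3), $\sigma$ is constant on each $lF\ne F$. So $\sigma$ is defined on all vertices of $X^s$ except $f^\pm$. Let $R$ consist of $f^+$ and the vertices $x$ with $\sigma(x)\cap\mc E_B\ne\emptyset$. An edge that left $F$ has both or neither of its endpoints in $R$. Any other edge from $x\in R$ to $y\notin R$, apart from the new edge at $F$, is dual to some $U\in\mc E_B$ with $\sigma(x)=\sigma(y)\cup\{U\}$. Then $U$ crosses the members of the nonempty set $\sigma(y)\subseteq\mc E\smallsetminus\mc E_B$, so $U\in\mc U$.
\end{proof}

Let $Z$ be the region containing $f^+$, and put $K=L_Z$. Let $Z'$ be the subcomplex of $X$ spanned by the original vertices in $Z$ and by those $lF$ for which $lf^+$ or $lf^-$ lies in $Z$. Define
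\[
\hat B=\{g\in G:gx_0\in Z'\}.
\]
An element of $L$ taking a vertex of $Z$ into $Z$ lies in $K$. Hence the cut edges incident to $Z$ form a $K$--finite set, and the translates $lF\subseteq Z'$ form at most two $K$--orbits. We declare $lQ$ active when $l\in L$ and $lF\subseteq Z'$.

\begin{lemma}\label{L:convex}
The complex $Z'$ is convex, and $K$ acts cocompactly on $Z'\cap Y$. In particular, $K$ is relatively quasiconvex.
\end{lemma}

\begin{proof}
Let $\gamma$ be a combinatorial geodesic between vertices of $Z'$. Its endpoints are joined by a path that crosses no member of $L\mc U$, so $\gamma$ crosses none either. It determines a path $\gamma^s$ in $X^s$ with endpoints in $Z$, where we add a new edge at either end if necessary. Each $lF$ is convex, so $\gamma^s$ uses each new edge at most once.

Close up $\gamma^s$ by a path in $Z$. This loop passes between $lR$ and its complement an even number of times. By Lemma~\ref{L:cut}, it can do so only along the new edge at $lF$. Hence $\gamma^s$ uses no new edge. So $\gamma^s\subseteq Z$ and $\gamma\subseteq Z'$.

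In particular, every edge of $Z'$ is an edge of $Z$ or lies in some $lF\subseteq Z'$. Since $Y$ is $L$--cocompact, $Z'\cap Y$ has finitely many $K$--orbits of edges. Cocompactness follows as in Lemma~\ref{L:component}, and relative quasiconvexity follows from Lemma~\ref{L:basic}.
\end{proof}

\begin{lemma}\label{L:path}
For any vertices $x,y$ of $X$, the set
$\{g\in G: gx\in Z'\smallsetminus LF,\ gy\notin Z'\}$
is $K$--finite.
\end{lemma}

\begin{proof}
Fix a path $\gamma$ from $x$ to $y$. For $g$ in this set, the path in $X^s$ determined by $g\gamma$ leaves $Z$ along a cut edge $e$. After multiplying $g$ by an element of $K$, there are finitely many possibilities for $e$. So we may fix $e$ and the part of $\gamma$ that is sent to it.

If $e$ is dual to a member of $L\mc U$, then $g$ lies in a single right coset of $G_e$. The group $L_e$ lies in $K$, and it has finite index in $G_e$ by Proposition~\ref{P:over}(2). So these $g$ form a $K$--finite set.

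Suppose $e$ is the new edge at $lF$. Then $g=lqg_0$ with $g_0$ fixed and $q\in Q$. The chosen part of $g_0\gamma$ enters and leaves $F$ across fixed hyperplanes $U,U'\in\mc E$, and exactly one of $qU,qU'$ lies in $\mc E_B$. By \eqref{E:almost}, these $q$ form an $H$--finite set. The group $H^l$ fixes $lf^\pm$ and so lies in $K$. Again the elements $g$ form a $K$--finite set.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:extend}]
Lemma~\ref{L:path}, applied to pairs of points of $Gx_0$, shows that $\hat B$ is $K$--almost invariant.

\textbf{Case 1: the coset $gQ'$ is not active.}
If $K\cap(Q')^g$ is infinite, it fixes a vertex $y\in Z'\cap Y\cap gF_{Q'}$. As the coset is not active, $y\notin LF$, so $(Q')^g$ is not $L$--conjugate to $Q$. By Proposition~\ref{P:over}(4), the subgroup $L_y\le K$ has finite index in $(Q')^g$.

Now suppose $K\cap(Q')^g$ is finite, and let $Q'$ fix the vertex $v$. If $gv\notin Z'$, Lemma~\ref{L:path} for the pair $(x_0,v)$ shows that $\hat B\cap gQ'$ is finite. If $gv\in Z'$, then $gv\notin LF$, and the lemma for $(v,x_0)$ shows that $gQ'\smallsetminus\hat B$ is finite. So $gQ'$ is inert.

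\textbf{Case 2: the coset $lQ$ is active.}
We have $H^l\le K\cap Q^l\le L\cap Q^l=H^l$. The edges of $Y$ leaving $F$ form an $H$--finite set, and hence so do the members of $\mc E$ that cross $Y$. Let $E$ be the set of $q\in Q$ such that, for some $i$, one of the following holds:
\begin{itemize}
\item $qU_i$ equals or crosses a member of $\mc E$ that crosses $Y$;
\item exactly one of the statements $qU_i\in\mc E_B$ and $q\in B$ is true.
\end{itemize}
Then $E$ is $H$--finite.

Suppose $\pi(g)\notin E$. No member of $\sigma(gx_0)$ crosses $Y$, and in particular none lies in $\mc U$. So $\sigma(gx_0)$ is contained in $\mc E_B$ if $\pi(g)\in B$, and is disjoint from $\mc E_B$ otherwise. A shortest path from $F$ to $gx_0$ leaves $Y$ at once, and by convexity it never returns. Since $Y$ contains $LF$ and all edges dual to $L\mc U$, the vertex $gx_0$ lies in the region of $f^+$ if $\pi(g)\in B$, and in the region of $f^-$ otherwise. Exactly one of $lf^\pm$ lies in $Z$, so translating by $l$ gives (2).
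\end{proof}

\section{Cubulating with respect to a refined peripheral structure}\label{S:main}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Necessity in (1) follows from Proposition~\ref{P:refine}, Theorem~\ref{T:EG} and Lemma~\ref{L:basic}(2). Necessity in (2) is the theorem of Sageev and Wise \cite{SW15} that a full relatively quasiconvex subgroup of a cubulated group acts cocompactly on a convex subcomplex.

For sufficiency, we may assume $G\notin\mc Q$. Let $X$ be the given complex for $(G,\mc Q)$, and let $X_Q$ be the given complex for $Q$, with base vertex $o$. Take one halfspace for each $Q$--orbit of hyperplanes of each $X_Q$. It gives a pair $(B,H)$ in $Q$, which we extend to a pair $(\hat B,K)$ by Proposition~\ref{P:extend}. Add one pair for each $G$--orbit of hyperplanes of $X$. Let $C$ be the cube complex dual to this finite collection.

\textbf{Claim: a subgroup $J$ with bounded orbits in $C$ is finite or is conjugate to a subgroup of some $Q\in\mc Q$ that fixes a point of $X_Q$.}
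By Section~\ref{SS:walls}, $J$ has bounded orbits in $X$, so it fixes a point of $X$. If $J$ is infinite, we may therefore assume $J\le Q$. For a pair extended from $Q$, the set $Q/H$ embeds in $G/K$. Also $\pi$ is the identity on $Q$, so $\hat B\cap Q$ or its complement differs from $B$ by an $H$--finite set. Hence $d_B-d_{\hat B}$ is bounded above on $Q$. So $J$ has bounded orbits in $X_Q$, which proves the claim.

\textbf{Part (1).}
Each $H$ is relatively quasiconvex in $(Q,\mc P_Q)$. Each wall subgroup meets each maximal parabolic of $(G,\mc Q)$ in a finite group, a finite index subgroup, or one of the groups $H^l$. By Proposition~\ref{P:refine}, it is relatively quasiconvex in $(G,\mc P)$.

We check that every coset $gP$ with $P\in\mc P_Q$ is inert for every pair. This is clear if $gQ$ is inert. Otherwise $g=lq$, where $lQ$ is active and $q\in Q$. Then $K\cap P^g=(H\cap P^q)^l$, and $qP$ is inert for $(B,H)$ by Lemma~\ref{L:inert}. Proposition~\ref{P:extend}(2) now shows that $gP$ is inert.

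It follows that the wall stabilizers are full in $(G,\mc P)$. By Lemma~\ref{L:inert}, each $C(P)$ is finite. So $P$ fixes a point of $C$, and the action is cocompact by Theorem~\ref{T:HW}.

Let $c$ be a cube of $C$ with infinite stabilizer. By the claim, we may assume $G_c\le P\in\mc P$. Choose a vertex $v\in C(P)$, so that $Pv$ is finite. Each of the finitely many hyperplanes separating $v$ from a vertex of $c$ is preserved by a finite index subgroup of $G_c$. By fullness, it is preserved by a finite index subgroup of $P$. So a finite index subgroup of $P$ fixes $v$ and all of these hyperplanes, and therefore fixes $c$. The action of $(G,\mc P)$ on $C$ is relatively geometric.

\textbf{Part (2).}
By the claim, cell stabilizers are finite. By Theorem~\ref{T:HW} for $(G,\mc Q)$, it suffices to show that each $Q$ acts cocompactly on $C(Q)$.

By Lemma~\ref{L:inert} and Proposition~\ref{P:extend}, all but finitely many of the walls that cut $Q$ have the form $W=ql\inv\hat B$. Here $q\in Q$, the set $B$ comes from a halfspace $\mathfrak h$ of $X_Q$, and $l$ takes at most two values for each $B$. Put $\phi(g)=\pi(g)o$. The set $Eo$ lies at bounded distance from the hyperplane bounding $\mathfrak h$. So there is a convex neighborhood $N_W$, of uniform radius, of the hyperplane bounding $q\mathfrak h$ such that a side of $W$ agrees with $\phi\inv(q\mathfrak h)$ outside $\phi\inv(N_W)$.

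If $N_W$ and $N_{W'}$ are disjoint, then the sides of $W$ and $W'$ that face away from one another are disjoint, so $W$ and $W'$ do not cross. By Helly's theorem, the sets $N_W$ for any finite family of pairwise crossing walls share a vertex. The action on $X_Q$ is proper and cocompact, and $H$ preserves $l\inv\hat B$. So each vertex lies in $N_W$ for finitely many $W$, and there are finitely many $Q$--orbits of pairwise crossing families of walls that cut $Q$. Thus $C(Q)$ is finite-dimensional. Its maximal cubes are determined by their hyperplanes, so it is $Q$--cocompact.
\end{proof}

\section{Small Cancellation Free Products with Property (T)}\label{S:T}

We find exponentially many (in $j$) words of length about $2^j$ such that equating them to \emph{any} words of polynomial length forces property (T). There are so few long words that the short ones can be chosen with tiny overlaps.

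\subsection{Small cancellation over free products}
Let $\Gamma=A_1*\dots*A_n$, and let $|\cdot|$ be syllable length. We use the conventions of \cite[Section V.9]{LS77}. A \textbf{piece} is a common prefix, in semi-reduced form, of two distinct members of the symmetrized set of relators. The condition $C'(\lambda)$ says that every relator $r$ has $|r|>1/\lambda$ and that its pieces are shorter than $\lambda|r|$. The condition $C(p)$ says that no relator is a product of fewer than $p$ pieces.

Our relators will be cyclic words whose consecutive letters lie in different factors. Deleting the first and last syllables of a piece leaves its \textbf{core}. A nonempty core occurs at two different positions in the cyclic words $r^{\pm1}$.

We use two facts from \cite[Sections V.4, V.9]{LS77}. First, a nontrivial cyclically reduced $u$ in the normal closure of the relators bounds a reduced diagram with at most $2|u|$ boundary edges. Its interior arcs are labelled by pieces, and the two adjacent faces give two different positions. Second, under $C(6)$, some face is bounded by a subpath of the boundary and at most three interior arcs.

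\subsection{A criterion for property (T)}

\begin{proposition}\label{P:T}
Let $T$ be a finite generating set of $\Gamma$, and let $t_0\in T$. There are constants $N_0,d$ and lists $S_j$ of $N_0d^j$ words, each a product of $2^j$ members of $\{t_0\}\cup t_0T$, with the following property. Let $G$ be a quotient of $\Gamma$ in which every member of $S_j$ has $T$--length at most $\ell$. If $4N_0\ell^2<(\frac32)^j$, then $G$ has property (T).
\end{proposition}

\begin{proof}
For every perfect square $N$, there is an $8$--regular multigraph on $N$ vertices whose nontrivial eigenvalues have absolute value at most $5\sqrt2$ \cite[Theorem 8.2]{HLW06}. Its twelfth power has degree $d=8^{12}$, and its averaging operator has norm at most $\frac14$ on functions of mean zero. The same bound holds for functions with values in a Hilbert space. Let $E_N$ be the list of its $dN$ directed edges.

Let $S_0$ list $\{t_0\}\cup t_0T$, with repetitions so that its length $N_0$ is a perfect square. Given $S_j=(s_1,\dots,s_N)$, put $S_{j+1}=(s_is_k)_{(i,k)\in E_N}$.

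Let $G$ act by isometries on a real Hilbert space. For a list $S=(s_1,\dots,s_N)$, put
\[
V(S)=\inf_{x,y}\frac1N\sum_i\|s_ix-y\|^2,
\qquad
\delta=\inf_x\max_{t\in T}\|tx-x\|.
\]
For $S=S_j$ and fixed $x,y$, set $\alpha_k=s_kx$ and $\beta_i=s_i\inv y$, with means $\bar\alpha$ and $\bar\beta$. Then $\Var\alpha\ge V(S_j)$. Also $\Var\beta\ge V(S_j)$, because $\|\beta_i-\bar\beta\|=\|y-s_i\bar\beta\|$. Averaging over $(i,k)\in E_N$ gives
\begin{align*}
\mathbb E\,\|s_is_kx-y\|^2
&=\|\bar\alpha-\bar\beta\|^2+\Var\alpha+\Var\beta
-2\,\mathbb E\,\langle\alpha_k-\bar\alpha,\beta_i-\bar\beta\rangle\\
&\ge\tfrac34(\Var\alpha+\Var\beta).
\end{align*}
Hence $V(S_{j+1})\ge\frac32V(S_j)$.

Since $\|tx-x\|\le\|t_0tx-y\|+\|t_0x-y\|$, we have $\delta^2\le4N_0V(S_0)$. Taking $y=x$ gives $V(S_j)\le\ell^2\delta^2$. Therefore
\[
(\tfrac32)^j\delta^2\le4N_0V(S_j)\le4N_0\ell^2\delta^2,
\]
and so $\delta=0$. By Shalom's theorem \cite[Theorem 6.1]{Sha00}, a finitely generated group has property (T) if all of its isometric actions on Hilbert spaces have almost fixed points.
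\end{proof}

\subsection{Discs tiled by almost equilateral hexagons}
The next lemma is where $\lambda>\frac16$ enters. Side lengths may change by a fixed ratio from one hexagon to the next, and this allows a long arc to have a very short detour.

\begin{lemma}\label{L:disc}
Fix $\theta>1$ and $c_0\ge1$. For all large $j$ and all integers $2^j\le N\le c_02^j$, there are a disc $D$ tiled by hexagons, with vertices of valence at most three, a proper \textbf{base arc} in $\partial D$, and integer lengths for the sides, such that:
\begin{enumerate}
\item the base arc has length $N$ and contains at most one side of each hexagon;
\item the rest of $\partial D$ has length $O(j^9)$;
\item every side has length at least $j^3$, and the lengths of two sides of one hexagon have ratio at most $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Remove one open hexagon $O$ from the regular hexagonal tiling of the plane, and let $\Omega$ be the universal cover of what remains. The polar angle about the center of $O$ lifts to a real function on $\Omega$. The line $\partial\Omega$ consists of sides $e_i$, $i\in\mathbb Z$, with midpoints at angles $i\pi/3$. They lie in distinct hexagons. Say that a hexagon is in ring $t$ if its image is at gallery distance $t$ from $O$.

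Put $k=j^2$. Let $D$ be the union of the hexagons in rings $1,\dots,k$ whose centers have angle in $[-k\pi/3,k\pi/3]$. Ring $t$ contributes a chain of $2kt+1$ hexagons, and consecutive chains meet in an arc. So $D$ is a disc with at most $3k^3$ hexagons. Its base arc is $e_{-k}\cdots e_k$.

Call two sides adjacent if they share a vertex, and let $\rho(e)$ be the resulting distance from $e$ to $e_0$. Ring number and angle change by bounded amounts between adjacent sides. So there is an absolute constant $\kappa>0$ with $\rho(e)\ge\kappa j^2$ for every side of $\partial D$ outside the base arc.

Choose $\eta>1$ with $\eta^3<\theta$, and put
\[
f(e)=j^3+\mu\,\eta^{-\rho(e)},
\]
where $\mu$ is determined by $\sum_{|i|\le k}f(e_i)=N$. For large $j$ we have $0\le\mu\le c_02^j$. Round each $f(e)$ up or down, keeping this sum equal to $N$. Sides of one hexagon are at distance at most three, so (3) holds for large $j$. Since $c_02^j\eta^{-\kappa j^2}\to0$, the $O(j^6)$ sides of $\partial D$ outside the base arc have length at most $j^3+1$. This gives (2).
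\end{proof}

\subsection{The relators}
Fix nontrivial elements $a\in A_1$, $b\in A_2$ and $c\in A_3$. Call a normal form \textbf{good} if it starts in $A_1$ and ends outside $A_1$. Good words concatenate to good words. They also generate $\Gamma$. Indeed, a nontrivial $x\in A_i$ with $i\ne1$ equals $(ay)\inv(ayx)$ for $y\in\{b,c\}\smallsetminus A_i$, and $xb$ is good for nontrivial $x\in A_1$. Choose a finite generating set $T$ of good words, and let $S_j$ be given by Proposition~\ref{P:T}. Each entry $w$ of $S_j$ is good, and $2^j\le|w|\le c_02^j$ for a constant $c_0$.

Take $j$ large and put $m=j^2$. For each entry $w$ of $S_j$, take a separate disc $D_w$ as follows.
\begin{itemize}
\item For $C'(\lambda)$, assume $\frac16<\lambda\le\frac15$, and use Lemma~\ref{L:disc} with $N=|w|$ and $1<\theta<6\lambda$.
\item For $C(p)$, assume $p\ge7$, and let $D_w$ be a single face with two sides: a base arc of length $|w|$ and a side of length $j^3$.
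\end{itemize}
Subdivide the sides into oriented unit edges, and label the base arc by $w$. The sides outside the base arc are \textbf{coded}. A \textbf{window} is an oriented path of $m$ edges inside a coded side or a base arc.

\begin{lemma}\label{L:label}
For large $j$, the edges of the coded sides can be labelled by $a,b,c$ so that:
\begin{enumerate}
\item distinct edges with a common vertex have labels in different factors;
\item a window in a coded side spells a different word from every other window in $\bigsqcup_w D_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Valences are at most three, so we can label the end edges of the coded sides consistently with (1). Extend along each coded side so that, apart from at most three edges at each end, it reads $a*a*\cdots*a$. Replace each $*$ by $b$ or $c$, independently and uniformly. Then (1) holds for every outcome.

Compare a coded window with another window by pairing their $i$th edges. The first window has at least $m/2-2$ random edges. At most one edge is paired with itself, and each edge lies in at most two pairs. So for large $m$ there are $m/8$ disjoint pairs of distinct edges, each containing a random edge. These pairs match independently, each with probability at most $\frac12$. The two windows therefore agree with probability at most $2^{-j^2/8}$. The number of windows is at most exponential in $j$, so (2) holds with positive probability.
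\end{proof}

Let $\mc R$ be the set of boundary words of the faces of all the $D_w$, and let $G$ be the quotient of $\Gamma$ by the normal closure of $\mc R$.

\begin{lemma}\label{L:piece}
Suppose a word $u$ occurs in the boundary of a face $\Pi$ and also at a different position, in the boundary of a face $\Pi'$. Then one of the following holds:
\begin{enumerate}
\item $\Pi\ne\Pi'$, and both occurrences are the same subpath of a coded side shared by $\Pi$ and $\Pi'$;
\item the occurrence in $\partial\Pi$ contains fewer than $4m$ coded edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose the first occurrence contains $2m$ consecutive edges of a coded side $s$. All sides have length at least $m$, so $m$ consecutive edges among the corresponding ones in $\partial\Pi'$ lie in a single side. By Lemma~\ref{L:label}(2), they form the same window as in $s$. The positions differ, so $\Pi'$ is the other face containing $s$. At each end of $s$, the two faces continue along edges labelled in different factors. So $u$ lies in $s$, and (1) holds.

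Otherwise the first occurrence contains no whole coded side. Its coded edges lie in an initial and a terminal segment, each shorter than $2m$, and (2) holds.
\end{proof}

\subsection{The proofs of Theorems~\ref{T:sharp} and~\ref{T:classical}}

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
We show that $G$ has the required properties when $j$ is large.

\textbf{Small cancellation.}
Apply Lemma~\ref{L:piece} to the core of a piece. In the metric case, a piece of a relator $r$ is at most $4m+2$ longer than the longest side of its hexagon. So its length is at most $\frac\theta6|r|+4j^2+2$. This is less than $\lambda|r|$, because $|r|\ge6j^3$. Thus $C'(\lambda)$ holds, and so does $C(6)$. In the non-metric case no side is shared, so a piece meets at most $4m+2$ coded edges. A relator then needs at least $j^3/(4j^2+2)\ge p$ pieces.

\textbf{Property (T).}
The disc $D_w$ shows that $w$ equals, in $G$, a word of length $O(j^9)$ in $a,b,c$ and their inverses. Since $j^{18}=o((\frac32)^j)$, Proposition~\ref{P:T} applies.

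\textbf{The factors embed and $G$ is infinite.}
Let $u\ne1$ be cyclically reduced and trivial in $G$. Some face of a reduced diagram for $u$ is bounded by a subpath of the boundary and at most three pieces. A hexagon has at least five coded sides. So, in both cases, Lemma~\ref{L:piece} gives a coded side of this face in which each of the pieces meets at most $4m+2$ edges. That side has length at least $j^3$, so the cyclic word $u$ contains $m+2$ consecutive letters of it.

In particular $|u|>2$, so the factors embed and intersect trivially in pairs. They are therefore proper subgroups. By Lemma~\ref{L:label}(2), these $m+2$ letters do not have period two. So $u$ is not a power of $ab$, and $ab$ has infinite order in $G$.

\textbf{Relative hyperbolicity.}
It suffices to bound the area of a reduced diagram linearly in its boundary length \cite[Definition 3.7]{Hru10}. Consider a disc component with more than one face, and erase its vertices of valence two. Let $\deg\Pi$ be the number of arcs around a face $\Pi$, and let $\nu$ be the number of faces with a boundary arc. Call a face \textbf{special} if it has a boundary arc or has degree at least seven. By $C(6)$, every other face has degree six. Euler's formula gives $\sum_\Pi(6-\deg\Pi)>0$. Hence
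\[
\sum_{\deg\Pi\ge7}(\deg\Pi-6)\le5\nu
\qquad\text{and}\qquad
\sum_{\Pi\text{ special}}\deg\Pi\le41\nu.
\]
In the non-metric case every face is special, and we are done.

In the metric case, consider a non-special face, labelled by a hexagon $\Pi$ of some $D_w$. Each coded side $s$ of $\Pi$ has at least $4m$ edges in the core of one of the six arcs. By Lemma~\ref{L:piece}, $s$ is interior to $D_w$, and the face across that arc is labelled by the hexagon across $s$.

Now choose a gallery in $D_w$ from $\Pi$ to a hexagon with a coded side in $\partial D_w$. Its length is at most $3j^6$. We can follow it in the diagram as long as the faces are non-special, and a face labelled by its last hexagon must be special. So every face reaches a special face in at most $3j^6$ steps through faces of degree six. The area is therefore at most $41\nu\cdot6^{3j^6+1}$. Since $j$ is fixed, summing over the disc components gives a linear bound.

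Finally, $G$ fixes a point of every CAT(0) cube complex on which it acts cocompactly \cite{NR97}. In a relatively geometric action, the infinite group $G$ would then lie in a peripheral subgroup.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:classical}]
Apply the construction to the free group $\langle a\rangle*\langle b\rangle*\langle c\rangle$, with $T=\{ab,ac,abc\}$. Every syllable of every relator is one of $a^{\pm1},b^{\pm1},c^{\pm1}$. So syllable length agrees with word length on the relators, and every classical piece is a piece over the free product. The presentation $\langle a,b,c\mid\mc R\rangle$ therefore satisfies the classical condition. The group is infinite and has property (T). It is hyperbolic because it is hyperbolic relative to cyclic subgroups.
\end{proof}

\end{document}
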